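# Simple geodesics on large hyperbolic surfaces converge to the Markovian triangulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take any sequence of closed hyperbolic surfaces that converges locally to the hyperbolic plane. We prove that a typical long simple closed geodesic, seen from a typical point, converges to the Markovian hyperbolic triangulation of Curien and Werner. The same holds for a Thurston-random measured lamination. The surfaces need not be random, and no bound on the spectral gap or the systole is assumed. We also construct the Markovian triangulation from Gaussian noise, as the unique stationary solution of a Möbius-invariant Langevin equation.

## 1. Introduction

### Previous work

Curien and Werner [CW] proved that there is a unique complete Möbius-invariant random ideal triangulation of the hyperbolic plane with a spatial Markov property. They asked for:

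1. a construction that explains why it exists;
2. natural models that converge to it;
3. natural invariant dynamics that preserve it.

On a fixed closed hyperbolic surface, simple geodesics occupy a nowhere dense set [BiS]. Mirzakhani [Mi] proved that long simple closed geodesics equidistribute towards the Thurston measure on measured laminations. Erlandsson and Souto [ES] described their average distribution in the unit tangent bundle.

In large genus, Delecroix, Goujard, Zograf and Zorich [DGZZ] determined the topological type of a random multicurve. Bowen, Rafi and Vallejos [BRV] announced the local limit of Masur–Veech random translation surfaces. Both works rest on volume asymptotics for moduli spaces. To my knowledge, the local geometry of a typical simple geodesic was not known for any sequence of hyperbolic surfaces of growing genus, random or not.

### Conventions

Let $\mathbb H$ be the upper half-plane, with base point $o=i$, area $dA$ and isometry group $G=PSL_2(\mathbb R)$. *Invariant* means $G$-invariant in law.

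A *triangle* is an open ideal triangle. A *triangulation* $\mathbf T$ is a family of disjoint triangles covering almost every point, and $T(z)$ is the one containing $z$. A *measured lamination* is a Radon measure on unoriented geodesics whose support, the set of *leaves*, has no crossings. A triangulation *carries* it if no leaf meets a triangle. We use vague topologies, viewing triangulations as counting measures on the space of triangles.

The Markovian triangulation $\mathbf T$ carries a canonical measured lamination $\lambda$, its local time (§2). We call $(\lambda,\mathbf T)$ the *Markovian pair*.

Closed oriented hyperbolic surfaces $X_n$ *converge to* $\mathbb H$ in the Benjamini–Schramm sense if, for every $R$, the proportion of $X_n$ with injectivity radius below $R$ tends to $0$. This holds for congruence arithmetic surfaces [A+] and, in probability, for Weil–Petersson random surfaces [Mo].

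Let $\nu_X$ be the probability measure on $\mathcal{ML}(X)$ proportional to $e^{-\ell_X}\,d\mathrm{vol}_{Th}$, where $\ell_X$ is length and $\mathrm{vol}_{Th}$ is Thurston measure. Almost every lamination is maximal, meaning that its complement consists of triangles. The *view* of a lamination from $v\in T^1X$ is its lift under the covering $\mathbb H\to X$ that sends the upward unit vector at $o$ to $v$.

### Results

**Theorem 1.** *Let $X_n$ converge to $\mathbb H$. Let $\mu_n$ have law $\nu_{X_n}$, and let $v_n\in T^1X_n$ be uniform and independent of $\mu_n$. Then the view of $\mu_n$ from $v_n$, together with its complementary triangulation, converges in law to the Markovian pair. The conditional law given $\mu_n$ and the conditional law given $v_n$ both converge in probability to the same limit.*

For a simple closed geodesic $\alpha$ on a surface of genus $g$, let $\mathbf P_\alpha$ be the law of the view of $\frac{6g-6}{\ell(\alpha)}\alpha$ from a uniform unit vector.

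**Corollary 2.** *Let $X_n$ converge to $\mathbb H$. For every neighbourhood $\mathcal U$ of the law of $\lambda$,*
$$\lim_{n\to\infty}\ \liminf_{L\to\infty}\ \frac{\#\{\alpha:\ \ell(\alpha)\le L,\ \mathbf P_\alpha\in\mathcal U\}}{\#\{\alpha:\ \ell(\alpha)\le L\}}=1,$$
*where $\alpha$ runs over all simple closed geodesics of $X_n$, or over those of any one topological type.*

Vague convergence to $\lambda$ forces local Hausdorff convergence of the union of the leaves. Indeed, all sides of triangles of $\mathbf T$ are leaves of $\lambda$, and a limit of leaves cannot cross them. So the curve itself, as a set, looks like the Markovian triangulation.

In §3 we attach holomorphic quadratic differentials $q_\mu$ to laminations $\mu$ and $s_{\mathbf U}$ to triangulations $\mathbf U$. We also define a smoothed length density $h_\mu$. In the disc model, put
$$W_t=\frac2{\sqrt\pi}\sum_{k\ge0}\sqrt{(k+1)(k+2)(k+3)}\,B_k(t)\,z^k\,dz^2,$$
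where the $B_k$ are independent two-sided planar Brownian motions. This process is invariant. Write $(\tau_tW)_r=W_{t+r}-W_t$.

**Theorem 3.** *There is a measurable $G$-equivariant function $\Phi$ of $(W_r)_{r\le0}$ with the following properties. The process $(\lambda_t,\mathbf T_t)=\Phi(\tau_tW)$ is a stationary reversible Markov process, its marginal is the Markovian pair, and*
$$q_{\lambda_t}-q_{\lambda_0}=-\int_0^t s_{\mathbf T_r}\,dr+W_t. \tag{1}$$
*It is the only solution of (1) that is stationary and invariant jointly with $W$, in which $\mathbf T_t$ carries $\lambda_t$, and for which $E\,h_{\lambda_0}(o)^2<\infty$.*

Corollary 2 answers the second question of [CW], and Theorem 3 gives answers to the first and third. The dynamics is continuous in the variable $q_{\lambda_t}$ and is mixing in space and time. We prove no rate of mixing and no rate of convergence.

### Method

In the coordinate $q_\mu$, the measure $\nu_X$ is log-concave (§4). Convexity of length in this coordinate is due to Thurston [Th]. We need a local form of it (§3), which is inspired by the volume formula of Barbot and Fillastre [BF].

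We then show that the Markovian pair satisfies the infinite-volume version of the integration by parts formula of $\nu_X$ (§5). This uses an exact discretization by Aldous's critical beta-splitting tree [Al, AJ]. Finally, we drive both systems by the same noise, in the spirit of Funaki and Spohn [FS]. Convexity forces them to agree (§§6–7).

## 2. The Markovian pair

Identify an interval $I=(a,b)$ with the geodesic joining its ends, and set
$$P_I(x)=\frac{(x-a)(b-x)}{b-a},\qquad u_I=\max(P_I,0).$$

We recall the construction of [CW, §4]. In the *fragmentation* $(\mathcal F_t)_{t\ge0}$ of an interval $I_0$, each current interval $I$ independently splits at $x$ at rate $dx/u_I(x)$. In terms of the relative position $\sigma\in(0,1)$, this rate is $d\sigma/(\sigma(1-\sigma))$. The fragment $I_t(x)$ containing a given point $x$ has monotone pure-jump endpoints; this is the "accordion" of [CW].

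A split of $(a,b)$ at $x$ creates the triangle $T=(a,x,b)$. We also write $T$ for the interval $(a,b)$, and $e,e'$ for its two children.

In the Markovian triangulation, $T(z)$ is distributed as Haar measure restricted to the triangles containing $z$. Given $T(z)$, the three remaining half-planes are filled independently by Möbius images of this fragmentation.

Put $S_t=\sum_{I\in\mathcal F_t}|I|^2$. Two uniform points are separated at rate $2$. Together with the compensation formula, this gives
$$E S_t=|I_0|^2e^{-2t},\qquad E\sum_T|T|\sqrt{|e||e'|}=\frac\pi2|I_0|^2. \tag{2}$$
Since $\log(1+x)\le\sqrt x$, we also have
$$\sum_{e\text{ child of }T}|e|\log\frac{|T|}{|e|}\le2\sqrt{|e||e'|}. \tag{3}$$

In each of the three half-planes around $T(o)$, define
$$\lambda=\int_0^\infty\sum_{I\in\mathcal F_t}\delta_I\,dt .$$
Every side of every triangle is a leaf of $\lambda$, since it is a one-sided limit in $t$ of some $I_t(x)$.

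The measure $\lambda$ is an equivariant function of $\mathbf T$, so the pair is invariant. To see this, join two triangles by a segment, and let $N_\varepsilon$ count the triangles that cut it in a piece longer than $\varepsilon$. With finitely many exceptions, these pieces have length comparable to $\min(\sigma,1-\sigma)$. By the law of large numbers for the Poisson process of splits along a branch, $N_\varepsilon/(2\log\frac1\varepsilon)$ tends to the $\lambda$-mass of the leaves separating the two triangles. These masses determine $\lambda$.

For the fragmentation of $I_0$, put $\varphi=\int_0^\infty\sum_{I\in\mathcal F_t}u_I\,dt$. Then
$$P(\sup\varphi<\eta)>0\qquad\text{for every }\eta>0. \tag{4}$$
Indeed, always follow the larger child. In any time interval there is, with positive probability, a split with $\sigma\in(\frac13,\frac23)$. After it, all fragments have length at most $\frac23|I_0|$.

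Apply this repeatedly to the finitely many fragments longer than $\varepsilon$. With positive probability, all fragments at time $\varepsilon$ have length at most $\varepsilon$. On this event, $\sup\varphi\le\int_0^\infty\sqrt{S_t}\,dt$ has conditional mean $O(\sqrt\varepsilon)$ by (2). This proves (4).

## 3. A local convexity inequality

### Quadratic differentials

Let $\mathcal Q$ be the space of holomorphic quadratic differentials on $\mathbb H$, with locally uniform convergence. For $z=x+iy$, set
$$(q,p)(z)=y^4\,\mathrm{Re}\big(q(z)\overline{p(z)}\big),\qquad |q|(z)=y^2|q(z)|,\qquad\langle q,p\rangle=\int(q,p)\,dA .$$
For a unit tangent vector $v\in\mathbb C$ at $w$, set
$$q[v]=\mathrm{Re}(q(w)v^2),\qquad K_v(z)=\frac{12}\pi\,\frac{\bar v^2}{(z-\bar w)^4}.$$
The Bergman reproducing formula says that $\langle q,K_v\rangle=q[v]$ whenever $\int|q||K_v|\,dA<\infty$. With
$$\kappa=\frac3{2\pi},$$
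we have $|K_v|(z)=k(z,w):=\frac\kappa2\cosh^{-4}(d(z,w)/2)$, which is integrable. The covariance of the noise is $E\,W_t[v]\,W_t[v']=2|t|\,K_v[v']$. In particular, $E|W_t|(o)^2=2\kappa|t|$.

For a vector field $\phi(t)\partial_t$ on the boundary with $\phi=O(1+t^2)$, define
$$q_\phi(z)=6\int\frac{\phi(t)\,dt}{(t-z)^4},\qquad m_\phi(z)=\frac2\pi\int\frac{y^2\,\phi(t)\,dt}{|t-z|^4}.$$
Both maps are $G$-equivariant, and $\Delta m_\phi=2m_\phi$. For a quadratic polynomial $P$ with leading coefficient $a$, we have $q_P=0$ and $m_P=(P(x)+ay^2)/y$.

Along a unit-speed geodesic $c$, the function $f=(\mathrm{Im}\,c)^2$ satisfies $f''-f=-3\,\mathrm{Re}\,\dot c^2$. Transport this identity by $z\mapsto1/(t-z)$ and integrate against $\phi$. This gives
$$(m_\phi\circ c)''-m_\phi\circ c=-\tfrac1\pi\,q_\phi[\dot c]. \tag{5}$$

For a geodesic $\gamma=(a,b)$, the function $n_\gamma=m_{P_\gamma}$ is the hyperbolic sine of the signed distance to $\gamma$. Put
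$$\theta_\gamma=q_{u_\gamma}=\frac{(b-a)^2}{(z-a)^2(z-b)^2},\qquad h_\gamma=2\,(m_{u_\gamma}-n_\gamma^+).$$
These definitions extend by equivariance to geodesics ending at $\infty$. Define $\vartheta\in(0,\pi/2]$ by $\sin\vartheta=1/\cosh d(z,\gamma)$. Computing with $\gamma=(0,\infty)$ and $u_\gamma(t)=t^+$ gives
$$|\theta_\gamma|=\sin^2\vartheta,\qquad h_\gamma=\tfrac2\pi(1-\vartheta\cot\vartheta).$$
Thus $h_\gamma$ and $|\theta_\gamma|$ are both comparable to $e^{-2d(z,\gamma)}$.

For a measured lamination $\mu$, put
$$q_\mu=\int\theta_\gamma\,d\mu(\gamma),\qquad h_\mu=\int h_\gamma\,d\mu(\gamma).$$
If $h_\mu$ is finite, then $q_\mu\in\mathcal Q$, $|q_\mu|\le Ch_\mu$, and
$$(2-\Delta)h_\mu=2\int(\text{arc length on }\gamma)\,d\mu(\gamma). \tag{6}$$

Call $\mu$ *tame* if $h_\mu(z)=O(e^{3d(o,z)/4})$. Lifts from closed surfaces are tame. An invariant $\mu$ with $h_\mu(o)\in L^2$ is almost surely tame, because $\int h_\mu^2e^{-3d(o,\cdot)/2}dA<\infty$ and $h_\mu$ varies by a bounded factor on unit balls.

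The Markovian $\lambda$ satisfies $h_\lambda(o)\in L^2$. To check this, move one side of $T(o)$ to $(-1,1)$ and $o$ to $iy$ with $y>1$. Then $|\theta_I|(iy)\le|I|^2$, and $\|S_t\|_2\le4e^{-t}$ by (2).

### Supporting functionals

Let $w$ lie in a triangle $T$, and let $c_1,c_2,c_3$ be the unit-speed rays from $w$ to the vertices $\xi_1,\xi_2,\xi_3$. There are unique $p_i>0$ with $\sum p_i=1$ and $\sum p_i\dot c_i(0)=0$. Define
$$\Lambda_{T,w}(q)=\frac2\pi\sum_ip_i\int_0^\infty e^{-r}\,q[\dot c_i(r)]\,dr .$$

**Lemma 4.**

*(a) Let $\psi\in C_c^\infty(\mathbb R)$ and let $T$ have finite vertices. Let $Q_T$ be the quadratic polynomial that agrees with $\psi$ at these vertices. Then $\Lambda_{T,w}(q_\psi)=2(m_\psi-m_{Q_T})(w)$.*

*(b) There are numbers $D_\gamma(T,w)\ge0$, positive exactly when $\gamma$ meets $T$, such that*
$$\Lambda_{T,w}(q_\mu)\le h_\mu(w)-\int D_\gamma(T,w)\,d\mu(\gamma)$$
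*whenever $h_\mu$ is finite and the left side converges absolutely. If $\mu$ is tame, equality holds.*

*Proof.* Define $\Lambda^R$ by replacing $e^{-r}$ with $1_{r<R}\sinh(R-r)/\cosh R$. This weight is at most $e^{-r}$ and tends to $e^{-r}$ as $R\to\infty$. Solving (5) along the three rays gives
$$\Lambda^R(q_\phi)=2m_\phi(w)-2\sum_ip_i\frac{m_\phi(c_i(R))}{\cosh R}.$$

For (a), take $\phi=\psi-Q_T$. It vanishes at the vertices, so the last sum tends to $0$.

For (b), take $\phi=u_\gamma$. We get
$$\Lambda^R(\theta_\gamma)=h_\gamma(w)-\sum_ip_i\frac{h_\gamma(c_i(R))}{\cosh R}-D^R_\gamma,\qquad D^R_\gamma=2\sum_ip_i\frac{n_\gamma^+(c_i(R))}{\cosh R}-2n_\gamma^+(w).$$
Taking $\phi=P_\gamma$ shows that $\sum_i p_i\,n_\gamma(c_i(R))/\cosh R=n_\gamma(w)$. Hence $D_\gamma^R\ge0$, by convexity of $x\mapsto x^+$.

Each $n_\gamma(c_i(R))/\cosh R$ is affine in $\tanh R$. So $D^R_\gamma$ is convex in $\tanh R$. It vanishes at $R=0$, and therefore increases to
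$$D_\gamma=2\sum_ip_i\beta_i\,u_\gamma(\xi_i)-2n_\gamma^+(w), \tag{7}$$
where $\beta_i>0$ does not depend on $\gamma$. This limit is positive exactly when $T$ has vertices strictly on both sides of $\gamma$.

Now integrate against $\mu$ and let $R\to\infty$. The terms $h_\mu(c_i(R))/\cosh R$ are nonnegative, and they tend to $0$ if $\mu$ is tame. ∎

For a triangulation $\mathbf U$, define
$$s_{\mathbf U}=\frac2\pi\int dA(w)\sum_ip_i\int_0^\infty e^{-r}K_{\dot c_i(r)}\,dr,$$
where the rays and weights are those of $w\in U(w)$. Let $b_{\mathbf U}\ge|s_{\mathbf U}|$ be the same integral with $|K|$ in place of $K$. If $\int b_{\mathbf U}|q|\,dA<\infty$, then
$$\langle s_{\mathbf U},q\rangle=\int\Lambda_{U(w),w}(q)\,dA(w). \tag{8}$$

**Proposition 5.** *Let $\mathbf U$ be an invariant triangulation.*

*(a) $E\,b_{\mathbf U}(o)$ is a universal constant, and $\|b_{\mathbf U}(o)\|_2$ is universally bounded.*

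*(b) Let $\mu$ be jointly invariant with $\mathbf U$. Assume $E\,h_\mu(o)<\infty$ and $E[b_{\mathbf U}(o)\,|q_\mu|(o)]<\infty$. Then*
$$E\,(s_{\mathbf U},q_\mu)(o)\le E\,h_\mu(o). \tag{9}$$
*If equality holds, then almost surely $\mathbf U$ carries $\mu$ and $\Lambda_{U(o),o}(q_\mu)=h_\mu(o)$. Conversely, equality holds if $\mu$ is tame and carried by $\mathbf U$.*

*Proof.* We use mass transport [BeS]. If $F(z,w)$ is an invariant random kernel, nonnegative or integrable, then $E\int F(o,w)\,dA(w)=E\int F(z,o)\,dA(z)$. This holds because an element of $G$ exchanges any two points.

(a) Mass transport gives $E\,b_{\mathbf U}(o)=\frac2\pi\int k(z,o)\,dA(z)$.

For the second claim, put one vertex of a triangle at $\infty$, so that $T=\{0<x<1,\ y>y_0(x)\}$. For $f\ge0$,
$$\int_T\int_0^\infty e^{-r}f(x+ie^ry)\,dr\,dA=\int_Tf\,\log(y/y_0)\,dA .$$
Under normalized area on $T$, the variable $\log(y/y_0)$ is exponential with mean one. By invariance, the position of a given point within its triangle is uniform. Since $p_i\le1$, we obtain $b_{\mathbf U}(o)\le\int k(o,w)\rho(w)\,dA(w)$, where each $\rho(w)$ is a sum of three such exponential variables. Minkowski's inequality concludes.

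(b) Apply mass transport to
$$F(z,w)=\frac2\pi\sum_ip_i\int_0^\infty e^{-r}\,(K_{\dot c_i(r)},q_\mu)(z)\,dr .$$
The hypothesis gives absolute convergence. The reproducing formula then shows that $\Lambda_{U(o),o}(q_\mu)$ converges absolutely and has mean $E(s_{\mathbf U},q_\mu)(o)$. Lemma 4(b) and invariance give all the assertions. ∎

Two observations will be used below. First, a triangulation that carries the Markovian $\lambda$ equals $\mathbf T$, because all sides of triangles of $\mathbf T$ are leaves. Second, by Lemma 4(b), $T(z)$ is the unique maximizer of $T\mapsto\Lambda_{T,z}(q_\lambda)$. So $q_\lambda$ determines the Markovian pair.

## 4. Closed surfaces

Let $X$ have genus $g$. Let $Q(X)$ be its space of holomorphic quadratic differentials, with inner product $\langle q,p\rangle_X=\int_X(q,p)\,dA$. We use the following known facts.

* The map $\mu\mapsto d_X\ell_\mu$ is a homeomorphism from $\mathcal{ML}$ onto the cotangent space $Q(X)$ of Teichmüller space [Ke; Th, §5]. By Gardiner's formula [Ga], it is a constant multiple of $\mu\mapsto q_\mu$.
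* Thurston measure is a multiple of the volume of the Thurston symplectic form $\omega$, and it is Lebesgue measure in train-track charts [PH].
* At a maximal $\mu$, the tangent space of $\mathcal{ML}$ is the space $\mathcal H(\mu)$ of transverse cocycles. The derivative of $\ell_Y$ in the direction $\alpha\in\mathcal H(\mu)$ is $\omega(\alpha,\sigma_\mu(Y))$, where $\sigma_\mu$ is the real-analytic shear embedding of Teichmüller space into $\mathcal H(\mu)$ [Bo1, Bo2].
* The form $\sigma_\mu^*\omega$ is a fixed multiple of the Weil–Petersson form [SB].

**Proposition 6.** *The image of $\nu_X$ under $\mu\mapsto q_\mu$ has Lebesgue density proportional to $e^{-H}$, where $H(q_\mu)=\ell_X(\mu)$. The function $H$ is convex and Lipschitz. Almost everywhere, $\nabla H(q_\mu)=s_{\mathbf U}$, where $\mathbf U$ is the triangulation complementary to $\mu$.*

*Proof.* Work in a train-track chart with weights $w$, and write $\ell(w,Y)$ for length on the surface $Y$.

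We first note that $\partial_Y\ell$ is locally Lipschitz in $w$, locally uniformly in $Y$. By the first variation of length, its components are integrals along the lamination of smooth functions of the tangent line. As in [Bo2], approximate such a function within $O(e^{-cr})$ by a function of train paths of length $r$. The mass of each such path is $O(r)$-Lipschitz in $w$, and only polynomially many paths have positive mass. Summing over $r$ gives the Lipschitz bound.

The mixed distributional derivatives of $\ell$ commute. So, for almost every $Y$, the injective locally Lipschitz map $w\mapsto\partial_Y\ell$ has, at almost every $w$, the derivative
$$\alpha\longmapsto\omega\big(\alpha,\ d_Y\sigma_w(\cdot)\big).$$
By [SB], its Jacobian with respect to the Thurston and dual Weil–Petersson volumes depends only on $g$. By the area formula, the map sends Thurston measure to a fixed multiple of Lebesgue measure. This extends to every $Y$, because the map is jointly continuous, homogeneous in $w$, and nonzero for $w\ne0$.

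By (6), $\int_Xh_\mu\,dA=\ell_X(\mu)$. Apply Proposition 5(b) to views from a uniform unit vector. For every triangulation $\mathbf U$ of $X$ we get $\langle s_{\mathbf U},q_\mu\rangle_X\le\ell_X(\mu)$, with equality if $\mathbf U$ carries $\mu$. Every $\mu$ is carried by some triangulation. Hence $H=\max_{\mathbf U}\langle s_{\mathbf U},\cdot\rangle_X$, and the remaining claims follow. ∎

By homogeneity, $\ell_X$ has the Gamma$(6g-6)$ law under $\nu_X$. The view from a uniform vector therefore satisfies
$$E\,h_\mu(o)=\frac{6g-6}{4\pi(g-1)}=\kappa. \tag{10}$$

## 5. Integration by parts for the Markovian pair

Write $q=q_\lambda$ and $s=s_{\mathbf T}$. Let $\mathcal P\subset\mathcal Q$ consist of the differentials that extend smoothly to the closed disc. This space is $G$-invariant and contains every $K_v$, and $|p|\in L^1(dA)$ for $p\in\mathcal P$. By Fourier expansion, its elements are exactly the $q_\psi$ with $\psi$ a smooth vector field on the circle.

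**Proposition 7.** *For $p,p'\in\mathcal P$,*
$$E\big[e^{i\langle q,p\rangle}\langle s,p'\rangle\big]=i\langle p,p'\rangle\,E\,e^{i\langle q,p\rangle}. \tag{11}$$

We first work with the fragmentation of an interval $I_0$. Fix $\psi\in C_c^\infty(I_0)$, and let $a_T$ be the leading coefficient of $Q_T$. Define
$$A(\psi)=\sum_T\ \sum_{e\text{ child of }T}\log\frac{|T|}{|e|}\int_e(\psi''-2a_T)\,dx .$$
On $T$ we have $|\psi''-2a_T|\le C|T|$. So the series converges absolutely in $L^1$, by (2) and (3).

**Lemma 8.** *Let $f$ be real and continuous on $\overline{I_0}$, and let $\varphi$ be as in (4). Then*
$$\Big|E\Big[e^{i\int f\varphi}\Big(A(\psi)-i\int f\psi\Big)\Big]\Big|\le\int\frac{|\psi|}{u_{I_0}^2}.$$

*Proof.* **A discrete model.** Divide $I_0$ into $n$ equal cells, and sample $n$ independent uniform points. Let $\pi_n(x)$ be the grid point whose index is the number of sample points to the left of $x$. Almost surely, $\pi_n$ tends uniformly to the identity.

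Apply $\pi_n$ to the fragmentation and discard empty intervals. In the resulting process, an interval of $k$ cells splits into $j$ and $k-j$ cells at rate
$$\binom kj\int_0^1\sigma^{j-1}(1-\sigma)^{k-j-1}d\sigma=\frac k{j(k-j)}.$$
The total rate is $L_k=2\sum_{j<k}1/j$, with $L_1=0$. This is the critical beta-splitting tree. We write $L_e$ for the total rate of a grid interval $e$.

Let $w_e$ be the lifetime of each interval $e$ of the tree that has at least two cells. Give $w_{I_0}$ an independent fair sign. The product of $k/(j(k-j))$ over all splits telescopes to $n$. So the tree and its weights have density $\frac n2e^{-H_n}$, where
$$H_n=L_n|w_{I_0}|+\sum_{e\ne I_0}L_ew_e .$$

Let $\varphi_n=\sum_ew_eu_e$, restricted to the $n-1$ interior grid points. Every vector of $\mathbb R^{n-1}$ arises from exactly one non-crossing system of weights with $w_e\ge0$ for $e\neq I_0$. Indeed, $w_{I_0}$ must equal $\min(\varphi_n/u_{I_0})$. After subtracting $w_{I_0}u_{I_0}$, one continues in the same way between consecutive zeros.

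For each tree, the map $w\mapsto\varphi_n$ is linear and triangular. Its determinant is the product of the numbers $|I_0|\,j(k-j)/(nk)$, which does not depend on the tree. Hence $H_n$ is a continuous piecewise linear function of $\varphi_n$, and $\varphi_n$ has density proportional to $e^{-H_n}$ on $\mathbb R^{n-1}$.

Write $\int_n$ for the Riemann sum on the grid, and put $F_n=\exp(i\int_nf\varphi_n)$. Ordinary integration by parts gives
$$E[F_n\,\partial_\psi H_n]=i\Big(\int_nf\psi\Big)E F_n. \tag{12}$$

**The derivative of $H_n$.** Expand $\psi=\sum_ew_e(\psi)u_e$ on the grid, using the intervals of the tree. Then
$$\partial_\psi H_n=A_n-2\cdot1_{w_{I_0}<0}\,L_n\,w_{I_0}(\psi),\qquad A_n=\sum_eL_e\,w_e(\psi).$$
Here $w_{I_0}(\psi)$ is the value of $\psi/u_{I_0}$ at the first split point. By the formula for the splitting rates, the second term has mean absolute value $\int_n|\psi|/u_{I_0}^2$.

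For a grid triangle $T$ we have $Q_T=\sum_{e\supseteq T}w_e(\psi)P_e$, so $a_T=-\sum_{e\supseteq T}w_e(\psi)/|e|$. Summation by parts on the tree gives
$$A_n=-\sum_Ta_T\sum_{e\text{ child of }T}|e|\,(L_T-L_e)=\sum_T\sum_{e\text{ child of }T}\frac{L_T-L_e}2\int_e(\psi''-2a_T).$$
The second equality holds because $\sum(L_T-L_e)1_e=L_n$ almost everywhere on $I_0$, and $\int\psi''=0$.

**The limit.** Index the terms of $A_n$ by the triangles of the continuous fragmentation, and condition on that fragmentation. Each term is bounded and converges almost surely to the corresponding term of $A(\psi)$.

Suppose the two children contain $j,j'\ge1$ sample points, and put $k=j+j'$. By (3) and the bound $L_k-L_j\le4\log(k/j)$, the term is at most $Ck\sqrt{jj'}/n^2$ in absolute value. Since $k^2\le2k(k-1)$, Cauchy–Schwarz bounds its conditional mean by $C|T|\sqrt{|e||e'|}$. By (2) and dominated convergence, $A_n\to A(\psi)$ in $L^1$.

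Similarly, $\int_nf\,u_{\pi_nI}\to\int fu_I$ for each fragment $I$, and the conditional mean of its absolute value is at most $C|I|^2$. Also $w_{I_0}\to0$ in probability, so its sign has no effect in the limit. Thus $F_n\to e^{i\int f\varphi}$ in probability. Passing to the limit in (12) proves the lemma. ∎

**Lemma 9.** *Suppose that the part of $\mathbf T$ below the geodesic $I_0$ is the fragmentation of $I_0$. Then $\langle s,q_\psi\rangle=A(\psi)$ almost surely.*

*Proof.* Put $a(z)=a_{T(z)}$. Triangles that are not below $I_0$ have no vertex in $I_0$, so $Q_T=0$ for them. We claim that, for almost every $z=x+iy$,
$$y\,m_{Q_{T(z)}}(z)=\psi(x)+2\int_0^ya(x+i\eta)\,\eta\,d\eta. \tag{13}$$

Let $y_I(x)$ be the height of the geodesic $I$ above $x$. Let $\psi_I$ be the affine function that agrees with $\psi$ at the ends of $I$. On $T$, the left side of (13) is $Q_T(x)+a_Ty^2$, and on a side $I$ of $T$ this equals $\psi_I(x)$.

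Along $I=I_t(x)$, both $\psi_I(x)$ and $y_I(x)^2$ are smooth functions of the monotone pure-jump endpoints, so they change only by jumps. They tend to $\psi(x)$ and $0$ respectively. At the split $T$, the jump of the first is $a_T$ times the jump of the second. Summing the jumps proves (13).

Now use (8), Lemma 4(a), (13) and the identity $\int m_\psi(x+iy)\,dx=y^{-1}\int\psi$. For $Y\ge|I_0|$ we get
$$\langle s,q_\psi\rangle=-2\int_0^\infty\frac{d\eta}\eta\int a(x+i\eta)\,dx=\int_0^Y\!\!\int_{I_0}(\psi''-2a)\,\frac{dx\,dy}y .$$
The last integral converges absolutely, which justifies the exchange of integrals. This follows from (2), (3) and $\int_I\log y_I=|I|(\log|I|-1)$.

Write $\log y_I=\log|I|-1+\chi_I$, so that $\int_I\chi_I=0$. Put $B(I)=\int_I\psi''\chi_I$, which is $O(|I|^2)$. Integrating in $y$ over each triangle and over the region above $I_0$ gives
$$\langle s,q_\psi\rangle=A(\psi)+\sum_T\big(B(T)-B(e)-B(e')\big)-B(I_0).$$
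The process $\chi_{I_t(x)}(x)$ is pure-jump. So the sum over the splits up to time $t$ equals $B(I_0)-\sum_{I\in\mathcal F_t}B(I)$. Fubini's theorem applies here by (3), since the sum of $\sqrt{|e||e'|}$ over these splits has mean $\pi t|I_0|$. Finally, $\sum_{I\in\mathcal F_t}B(I)=O(S_t)\to0$. ∎

*Proof of Proposition 7.* Put $f=\frac\pi2\mathrm{Re}\,p$ on $\mathbb R$. If $\phi=u_I$ or $\phi\in C_c^\infty(\mathbb R)$, then $\langle q_\phi,p\rangle=\int f\phi$. To see this, replace $q_\phi(z)$ by $q_\phi(z+i\varepsilon)$, apply Fubini and the reproducing formula, and let $\varepsilon\to0$.

Let $\psi\in C_c^\infty(\mathbb R)$. Let $I_0\ni0$ be the side of $T(iY)$ that separates $iY$ from $0$. By scale invariance, for each $L$ the event $I_0\supset[-L,L]$ has probability tending to $1$ as $Y\to\infty$.

On this event, with $L$ large, condition on everything outside $I_0$ and apply Lemmas 8 and 9. The error is $O(L^{-2})$. Letting $Y\to\infty$ and then $L\to\infty$ proves (11) for $p'=q_\psi$. Invariance and a partition of unity on the circle give all $p'\in\mathcal P$. ∎

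Take $p'=K_v$ and $p=\varepsilon K_v$ in (11), and differentiate at $\varepsilon=0$. This gives $E\,q[v]\,s[v]=\kappa/2$. Add the same identity for $v$ rotated by $\pi/4$, and use Proposition 5(b). We obtain
$$E\,h_\lambda(o)=E\,(s,q)(o)=\kappa. \tag{14}$$
This is the same constant as in (10).

## 6. Proof of Theorem 3

We first need a rigidity statement for the transverse measure.

**Lemma 10.** *Let $\lambda'$ be jointly invariant with the Markovian pair, with $E\,h_{\lambda'}(o)<\infty$. Suppose that $\Lambda_{T(o),o}(q_{\lambda'})=h_{\lambda'}(o)$ almost surely, and that $\delta=q_{\lambda'}-q_\lambda$ is independent of $\mathbf T$. Then $\lambda'=\lambda$.*

*Proof.* Work in the disc with $o=0$. The mean $E|\delta|(z)$ is a finite constant. So the integrals $f(\xi)=\int_0^\infty e^{-r}\delta[\dot c_\xi(r)]\,dr$ along the rays from $0$ converge absolutely for almost every $\xi$, and $f\in L^1(S^1)$ almost surely.

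By Lemma 4(b), for almost every $T\ni o$,
$$\Lambda_{T,o}(\delta)-\Lambda_{T(o),o}(\delta)\ \le\ \Lambda_{T(o),o}(q_\lambda)-\Lambda_{T,o}(q_\lambda)=\int D_\gamma(T,o)\,d\lambda .$$
By (7), the right side is a linear combination of values, at the vertices of $T$, of the functions $\varphi$ of the three half-planes around $T(o)$. Its coefficients depend only on $T$ and $T(o)$. By (4) and independence, given $\delta$ and $T(o)$, it is arbitrarily small with positive probability.

Hence $\Lambda_{T,o}(\delta)\le\Lambda_{T_0,o}(\delta)$ for almost every pair of triangles $T,T_0\ni o$. So $\Lambda_{T,o}(\delta)=\frac2\pi\sum p_if(\xi_i)$ is almost everywhere constant in $T$.

Rotate $T$ and take the second Fourier coefficient in the angle. This gives $\hat f(2)\sum p_i\xi_i^2=0$ for almost every $T$. The sum is nonzero on an open set of triangles, for instance when $o$ is close to the middle of a side. Also $\hat f(2)$ is a nonzero multiple of $\delta(0)$. Thus $\delta(0)=0$, and $\delta\equiv0$ by invariance.

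It follows that $h_{\lambda'}(o)=h_\lambda(o)$, and so $h_{\lambda'}=h_\lambda$ everywhere. Both laminations are carried by $\mathbf T$, by Lemma 4(b). Now (6) gives $\lambda'=\lambda$. ∎

**Existence of a solution.** We follow the Dirichlet form method of [AR]. Consider functions $F=f(\langle q,p_1\rangle,\dots,\langle q,p_m\rangle)$ with $f\in C_b^\infty$ and $p_j\in\mathcal P$. Put
$$\nabla F=\sum_j\partial_jf\,p_j,\qquad\mathcal LF=\sum_{j,l}\partial_j\partial_lf\,\langle p_j,p_l\rangle-\langle s,\nabla F\rangle .$$
By approximation with trigonometric polynomials, (11) gives $E\langle\nabla F,\nabla F'\rangle=-E[F'\mathcal LF]$.

This form is therefore closable on $L^2$ of the law of $q$. Its closure is a conservative $G$-invariant Dirichlet form. The associated semigroup defines an invariant, stationary, reversible Markov process $(q_t)_{t\in\mathbb R}$. It is continuous in probability, and we take a measurable version. By §3, $q_t$ determines a Markovian pair $(\lambda_t,\mathbf T_t)$. Write $s_t=s_{\mathbf T_t}$.

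Apply the martingale problem to $F=e^{i\langle q,p\rangle}$ and use the product rule. We find that
$$\exp\Big(i\Big\langle q_t+\int_0^ts_r\,dr,\ p\Big\rangle+t\langle p,p\rangle\Big)$$
is a martingale. Thus $W_t:=q_t-q_0+\int_0^ts_r\,dr$ is a version of the Brownian motion of §1, and its future increments are independent of the past.

**Uniqueness.** Let $(\lambda'_t,\mathbf T'_t)$ be any solution in the class of Theorem 3, with differentials $q'_t,s'_t$. Couple it with the solution above, conditionally independently given $W$. This coupling is stationary and invariant.

The difference $q_t-q_t'$ is stationary and has $L^2$ derivative $-(s_t-s_t')$ at $o$. Therefore $E(q_0-q_0',s_0-s_0')(o)=0$. By the equality case of Proposition 5(b), this reads
$$\big[E\,h_{\lambda_0}(o)-E(s_0',q_0)(o)\big]+\big[E\,h_{\lambda_0'}(o)-E(s_0,q_0')(o)\big]=0 .$$
Both brackets are nonnegative by (9), so both vanish. The first gives $\mathbf T_0'=\mathbf T_0$.

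Apply this first to a second copy of the solution just constructed. Two copies that are conditionally independent given $W$ agree, so $(\lambda_0,\mathbf T_0)=\Phi(W)$ for a measurable $\Phi$. The increments after time $0$ are independent of $(\mathbf T_0,(W_r)_{r\le0})$, so $\Phi$ depends only on $(W_r)_{r\le0}$. Invariance of the joint law makes $\Phi$ equivariant.

For a general solution we now have $s_t'=s_t$, so $\delta=q_t'-q_t$ does not depend on $t$. Thus $(\delta,\tau_1W)$ has the law of $(\delta,W)$. Since $\tau_1$ is ergodic, $\delta$ is independent of $W$. The vanishing of the second bracket and Lemma 10 give $\lambda'_0=\lambda_0$. ∎

The covariance of $W$ decays in space, so $G$ acts on $W$ in a mixing way. In particular, the Markovian pair is $G$-ergodic.

## 7. Proofs of Theorem 1 and Corollary 2

On $Q(X_n)$, run the stationary Langevin diffusion for the density $e^{-H}$ of Proposition 6, and view it from $v_n$. This gives a stationary invariant process $(\lambda_t^n,\mathbf T^n_t,W^n_t)$ whose differentials satisfy
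$$q_t^n-q_0^n=-\int_0^ts_r^n\,dr+W_t^n. \tag{15}$$
Given $v_n$, the noise $W^n$ is $\sqrt2$ times a standard Brownian motion in $Q(X_n)$. We will prove that
$$(\lambda^n_0,\mathbf T^n_0,W^n)\ \longrightarrow\ (\Phi(W),W)\quad\text{in law}. \tag{16}$$

**Step 1: the noise converges.** Choose $R_n\to\infty$ so that the event $\mathcal E_n$, that the injectivity radius at $v_n$ is at least $R_n$, has probability tending to $1$. Given $v_n$, with deck group $\Gamma$, the covariance of $W^n_1$ is $2\sum_{\gamma\in\Gamma}K_{\gamma v}[v']$.

On $\mathcal E_n$ the orbit $\Gamma o$ is $2R_n$-separated. Since $k$ is integrable, the terms $\gamma\neq1$ sum to $o(1)$, uniformly for $v,v'$ in compact sets. The fields are Gaussian and holomorphic. Hence the conditional law of $W^n$ tends to the law of $W$ in $C(\mathbb R,\mathcal Q)$, uniformly on $\mathcal E_n$.

**Step 2: a subsequential limit.** Let $M_n=E[\,|q_0^n|(o)^2\mid v_n]^{1/2}$. Borell's lemma [Bor] says that, under a log-concave law, the $L^2$ norm of a seminorm is at most a universal multiple of its $L^1$ norm. With Proposition 6 and (10), this gives $EM_n\le C$.

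By (10), the intensity of $\lambda_0^n$ is a fixed multiple of the invariant measure on geodesics. Families of disjoint triangles form a compact space. So, along a subsequence,
$$(M_n,\lambda_0^n,\mathbf T_0^n,W^n)\to(M,\lambda',\mathbf T',W)\quad\text{in law},$$
and $(\lambda',\mathbf T',W)$ is invariant.

Every invariant triangulation has the same intensity, and counts of disjoint triangles in a compact set of triangles are bounded. So $\mathbf T'$ has this intensity too, and it covers almost every point. By Fatou's lemma, $E\,h_{\lambda'}(o)\le\kappa$.

Put $q'=q_{\lambda'}$ and $s'=s_{\mathbf T'}$. In a Skorokhod representation, $q^n_0\to q'$ in probability, because distant geodesics contribute uniformly little in expectation. Also $s_0^n(z)\to s'(z)$ in $L^1$. Indeed, the integrands defining $s$ and $b$ converge almost everywhere, and $E\,b$ is constant by Proposition 5(a), so the generalized dominated convergence theorem applies.

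Let $(\lambda_t,\mathbf T_t)=\Phi(\tau_tW)$, with differentials $q_t,s_t$. We must show that $(\lambda',\mathbf T')=(\lambda_0,\mathbf T_0)$.

**Step 3: projecting onto the noise.** In this step and the next, all differentials are evaluated at $o$. Put $\hat q=E[q'\mid W]$ and $\hat s=E[s'\mid W]$.

Let $\eta:[0,\infty)\to[0,1]$ be continuous with compact support, and put $\zeta_n=\eta(M_n)1_{\mathcal E_n}$. For bounded continuous $Y\ge0$, conditional Cauchy–Schwarz and Step 1 give
$$E\big[\zeta_nY(W^n)\,|q_0^n|\big]\le E M_n\,\big(\|Y(W)\|_2+o(1)\big).$$
Let $n\to\infty$ and then $\eta\uparrow1$. We get $E[Y|q'|]\le C\|Y\|_2$, and therefore
$$E\big[\,|q'|\ \big|\ W\big]\in L^2. \tag{17}$$

By (15) and stationarity given $v_n$, for $t>0$ and bounded continuous $Y$,
$$E\big[\zeta_n\,(Y(\tau_{-t}W^n)-Y(W^n))\,q_0^n\big]=-\int_0^tE\big[\zeta_nY(\tau_{-r}W^n)\,s_0^n\big]dr+E\big[\zeta_nY(W^n)\,W_t^n\big].$$
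We also have $E[\zeta_n(W_t^n,q_0^n)]=0$, because $W^n_t$ and $q^n_0$ are independent given $v_n$.

The cutoff $\zeta_n$ makes all these integrands bounded in $L^2$. So we may let $n\to\infty$, and then $\eta\uparrow1$ using (17). We obtain, in $L^2$,
$$\hat q\circ\tau_t-\hat q=-\int_0^t\hat s\circ\tau_r\,dr+W_t,\qquad E(W_t,\hat q)=0. \tag{18}$$

**Step 4: the triangulations agree.** By stationarity, $E(q_t,\hat q\circ\tau_t)$ does not depend on $t$. Expand it using (1) and (18). Since $E(q_0,W_t)=0$ and $E|W_t|^2=2\kappa t$, we get, as $t\downarrow0$,
$$0=-t\,E(s_0,\hat q)-t\,E(q_0,\hat s)+2\kappa t+o(t).$$
Both $s_0$ and $q_0$ are functions of $W$, so
$$E(s_0,q')+E(s',q_0)=2\kappa. \tag{19}$$

Proposition 5(b) applies to the first term by (17), because $b_{\mathbf T_0}(o)$ is a square-integrable function of $W$. It applies to the second term by Cauchy–Schwarz. With Step 2 and (14), it gives
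$$E(s_0,q')\le E\,h_{\lambda'}(o)\le\kappa,\qquad E(s',q_0)\le E\,h_{\lambda_0}(o)=\kappa .$$
By (19), all these inequalities are equalities. Hence $\mathbf T'$ carries $\lambda_0$, so $\mathbf T'=\mathbf T_0$. Moreover, $\Lambda_{T_0(o),o}(q')=h_{\lambda'}(o)$ almost surely.

**Step 5: the transverse measures agree.** We now know that $s'=s_0$ is a function of $W$. So, for each $z$ and $\varepsilon>0$, there is a bounded continuous $Y$ with $\limsup_nE|s_0^n(z)-Y(W^n)|\le\varepsilon$. By stationarity, the same bound holds for $s_r^n(z)-Y(\tau_rW^n)$, uniformly in $r$.

It follows that $\int_0^1s_r^n\,dr$ converges to $\int_0^1s_r\,dr$, jointly with the variables of Step 2. Put $\delta=q'-q_0$. By (15) and (1), $(q_1^n,\tau_1W^n)$ converges in law to $(\delta+q_1,\tau_1W)$. By stationarity, it also converges to $(\delta+q_0,W)$.

Thus $(\delta,\tau_1W)$ has the law of $(\delta,W)$, and $\delta$ is independent of $W$ by ergodicity. Lemma 10 gives $\lambda'=\lambda_0$. This proves (16), and with it the first assertion of Theorem 1.

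**Step 6: conditional laws.** Given $\mu_n$, the law of the view is a random $G$-invariant probability measure. These random measures are tight, and their means converge to the law of the Markovian pair. That law is ergodic, hence extremal among invariant laws. So the random measures converge to it in probability.

For the conditioning on $v_n$, let $f$ be bounded and continuous. Approximate $f(\Phi(W))$ within $\varepsilon$ in $L^1$ by a bounded continuous $Y(W)$. By (16), $\limsup_nE|f(\lambda_0^n,\mathbf T_0^n)-Y(W^n)|\le\varepsilon$. By Step 1, $E[Y(W^n)\mid v_n]\to EY(W)$ in probability. This completes the proof of Theorem 1. ∎

*Proof of Corollary 2.* Fix $n$ and a topological type. By Mirzakhani's theorem [Mi], the measures $L^{-(6g-6)}\sum_\alpha\delta_{\alpha/L}$ converge to a positive multiple of Thurston measure. So, for a uniform $\alpha$ of length at most $L$, the lamination $\alpha/\ell(\alpha)$ converges in law to $\mu_n/\ell(\mu_n)$. There are finitely many types, so the same holds without fixing the type.

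The law of the view depends continuously on the lamination. For open $\mathcal U$, the inner limit inferior is therefore at least the probability that the view of $\frac{6g-6}{\ell(\mu_n)}\mu_n$ has its conditional law, given $\mu_n$, in $\mathcal U$.

The genus of $X_n$ tends to infinity, so $\ell(\mu_n)/(6g-6)\to1$ in probability. By Theorem 1, the probability above tends to $1$. ∎

## References

[A+] M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, *On the growth of $L^2$-invariants for sequences of lattices in Lie groups*, Ann. of Math. 185 (2017).

[AJ] D. Aldous, S. Janson, *The critical beta-splitting random tree III: the exchangeable partition representation and the fringe tree*, arXiv:2412.09655.

[Al] D. Aldous, *Probability distributions on cladograms*, in Random Discrete Structures, IMA Vol. 76 (1996).

[AR] S. Albeverio, M. Röckner, *Stochastic differential equations in infinite dimensions: solutions via Dirichlet forms*, Probab. Theory Related Fields 89 (1991).

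[BeS] I. Benjamini, O. Schramm, *Percolation in the hyperbolic plane*, J. Amer. Math. Soc. 14 (2001).

[BF] T. Barbot, F. Fillastre, *Quasi-Fuchsian co-Minkowski manifolds*, arXiv:1801.10429.

[BiS] J. Birman, C. Series, *Geodesics with bounded intersection number on surfaces are sparsely distributed*, Topology 24 (1985).

[Bo1] F. Bonahon, *Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form*, Ann. Fac. Sci. Toulouse 5 (1996).

[Bo2] F. Bonahon, *Geodesic laminations with transverse Hölder distributions*, Ann. Sci. École Norm. Sup. 30 (1997).

[Bor] C. Borell, *Convex measures on locally convex spaces*, Ark. Mat. 12 (1974).

[BRV] L. Bowen, K. Rafi, H. Vallejos, *Benjamini–Schramm limits of high genus translation surfaces: research announcement*, arXiv:2501.03474.

[CW] N. Curien, W. Werner, *The Markovian hyperbolic triangulation*, J. Eur. Math. Soc. 15 (2013).

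[DGZZ] V. Delecroix, É. Goujard, P. Zograf, A. Zorich, *Large genus asymptotic geometry of random square-tiled surfaces and of random multicurves*, arXiv:2007.04740.

[ES] V. Erlandsson, J. Souto, *Distribution in the unit tangent bundle of the geodesics of given type*, arXiv:2105.01320.

[FS] T. Funaki, H. Spohn, *Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model*, Comm. Math. Phys. 185 (1997).

[Ga] F. Gardiner, *Schiffer's interior variation and quasiconformal mapping*, Duke Math. J. 42 (1975).

[Ke] S. Kerckhoff, *Earthquakes are analytic*, Comment. Math. Helv. 60 (1985).

[Mi] M. Mirzakhani, *Growth of the number of simple closed geodesics on hyperbolic surfaces*, Ann. of Math. 168 (2008).

[Mo] L. Monk, *Benjamini–Schramm convergence and spectra of random hyperbolic surfaces of high genus*, Anal. PDE 15 (2022).

[PH] R. Penner, J. Harer, *Combinatorics of Train Tracks*, Princeton University Press (1992).

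[SB] Y. Sözen, F. Bonahon, *The Weil–Petersson and Thurston symplectic forms*, Duke Math. J. 108 (2001).

[Th] W. Thurston, *Minimal stretch maps between hyperbolic surfaces*, arXiv:math/9801039.
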